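\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,esint}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\inj}{\mathrm{inj}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\I}{\mathrm I}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\ls}{\lesssim}
\newcommand{\rr}{\mathsf r}
\newcommand{\qq}{\mathsf q}
\newcommand{\kk}{\mathsf k}
\newcommand{\HH}{\mathsf H}
\newcommand{\fg}{\mathfrak g}
\newcommand{\cW}{\mathcal W}
\newcommand{\cM}{\mathcal M}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}

\begin{document}

\title[The wave equation under a lower Ricci bound]{Dispersive estimates for the wave equation under lower bounds on Ricci curvature and injectivity radius}
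\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Strichartz estimates, endpoints included, and the squarefunction and spectral cluster estimates on complete Riemannian manifolds whose Ricci curvature and injectivity radius are bounded below. There is no loss of derivatives, and the constants depend on the manifold only through these two bounds and the dimension. This removes the two-sided bound on the full curvature tensor required by Chen and Smith. Examples show that neither of our hypotheses can be omitted.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a smooth complete Riemannian manifold of dimension $d\ge2$. Our only hypothesis is that, for some $\kappa\ge0$ and $i_0>0$,
\begin{equation}\label{hyp}
\Ric\ge-\kappa g,\qquad \inj(M)\ge i_0 .
\end{equation}
Put $\Lambda=\sqrt{-\Delta_g}$ and $H^s=(1+\Lambda^2)^{-s/2}L^2(M)$, and use the spectral calculus to solve
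\begin{equation}\label{wave}
(\p_t^2-\Delta_g)u=F,\qquad u(0)=u_0,\quad \p_tu(0)=u_1
\end{equation}
on $[-T,T]\times M$. A triple $(s,q,r)$ with $2\le q\le\infty$ and $2\le r<\infty$ is called \emph{admissible} if
$$
\frac1q+\frac dr=\frac d2-s,\qquad \frac1q\le\frac{d-1}2\Bigl(\frac12-\frac1r\Bigr),
$$
and \emph{sharp} if equality holds in the second condition. In the next three statements $T<\infty$ is arbitrary, and $C$ depends only on $d,\kappa,i_0,T$ and the exponents.

\begin{theorem}[\textbf{Strichartz estimates}]\label{thm:str}
Assume \eqref{hyp}, and let $(s,q,r)$ and $(1-s,\tilde q,\tilde r)$ be admissible. Then solutions of \eqref{wave} satisfy
$$
\|u\|_{L^q_tL^r_x}+\|u\|_{L^\infty_tH^s}+\|\p_tu\|_{L^\infty_tH^{s-1}}
\le C\bigl(\|u_0\|_{H^s}+\|u_1\|_{H^{s-1}}+\|F\|_{L^{\tilde q'}_tL^{\tilde r'}_x}\bigr).
$$
\end{theorem}

\begin{theorem}[\textbf{Squarefunction estimate}]\label{thm:sq}
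Assume \eqref{hyp}, and let $q_d=\frac{2(d+1)}{d-1}$, $s_d=1/q_d$. Then solutions of \eqref{wave} satisfy
$$
\|u\|_{L^{q_d}_xL^2_t}\le C\bigl(\|u_0\|_{H^{s_d}}+\|u_1\|_{H^{s_d-1}}+\|F\|_{L^1_tH^{s_d-1}}\bigr).
$$
\end{theorem}

\begin{corollary}\label{cor:cl}
Assume \eqref{hyp}. For $\lambda\ge1$ and $q_d\le q\le\infty$,
$$
\|\mathbf 1_{[\lambda,\lambda+1]}(\Lambda)f\|_{L^q}\le C\lambda^{d(\frac12-\frac1q)-\frac12}\|f\|_{L^2}.
$$
\end{corollary}

Neither half of \eqref{hyp} suffices alone, even in a much stronger form.

\begin{theorem}\label{thm:ex}
For $s=\frac12$, $q=r=q_d$, $F=0$ and $T=1$, the best constant in Theorem \ref{thm:str} is unbounded on each of the following classes:
\begin{enumerate}
\item metrics on $\R^d$ with sectional curvature $\ge-1$ that lie in a given $C^1$ neighborhood of the Euclidean metric;
\item complete metrics on $\R^d$, $d\ge3$, with sectional curvature $\le0$, and hence with infinite injectivity radius.
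\end{enumerate}
\end{theorem}

For the Euclidean metric, Theorem \ref{thm:str} originates with Strichartz \cite{Str}, and the endpoint is due to Keel and Tao \cite{KT}. For a fixed smooth compact manifold, Theorem \ref{thm:sq} is due to Mockenhaupt, Seeger and Sogge \cite{MSS}, and Corollary \ref{cor:cl} to Sogge \cite{So}. Smith \cite{Sm1,Sm2} and Tataru \cite{Ta} treated $C^{1,1}$ metrics, and the estimates can fail for $C^{1,\alpha}$ metrics when $\alpha<1$ \cite{SS,ST1}.

The closest earlier work is that of Chen and Smith \cite{CS}. They proved the three estimates on compact manifolds with $W^{1,p}$ metric, $p>d$, whose full curvature tensor is bounded. We know of no earlier result without loss that assumes only Ricci and injectivity radius bounds, even with a two-sided Ricci bound. The metrics of \cite{CS} need not be smooth. However, mollification approximates each of them in $C^1$ by smooth metrics with uniformly bounded curvature, and these satisfy \eqref{hyp} uniformly by \cite{CGT}. The estimates of \cite{CS} are thus limiting cases of ours.

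The class \eqref{hyp} is much larger. For instance, let $0<\alpha<1$, let $\zeta$ be a cutoff equal to $1$ near $0\in\R^2$, and let $\e$ be small. The metrics $\exp\bigl(-\e\zeta(x)(|x|^2+\sigma^2)^{\frac{1+\alpha}2}\bigr)|dx|^2$ have curvature between $-C$ and $C\e|x|^{\alpha-1}$, so its positive part has small integral along unit geodesic segments. They satisfy \eqref{hyp} uniformly as $\sigma\to0$, while their limit is no better than $C^{1,\alpha}$.

The argument of \cite{CS} rests on two facts. The geodesic flow is bilipschitz, and at frequency $h^{-1}$ the part of the metric above frequency $h^{-1/2}$ is a bounded perturbation of $\Lambda$. Neither is available here. What \eqref{hyp} gives is that $\Ric(\dot\gamma,\dot\gamma)$ is integrable, and the Hessians of distance functions are square integrable, along geodesics. Estimates of this type are due to Brocks \cite{Br}; see also \cite{DWY}. A related use of the Ricci tensor for quasilinear waves appears in \cite{KR}. We replace the first fact by building wave packets from mollified distance functions, in the spirit of \cite{ST2}. Their errors are integrable along the flow, as in \cite{MMT}.

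To replace the second fact we restore the frequencies of the metric one dyadic block at a time, by the smooth perturbation method of \cite{Ka,RS}. Each block is dominated by a weight with bounded integrals along geodesics. This alone makes its effect $O(1)$, which cannot be summed over the blocks. The weighted estimate one would like is of Mizohata--Takeuchi type, and that conjecture is false \cite{Ca}; see \cite{CIW} for versions with a power loss. But any power improvement of the trivial bound is enough for us. We obtain one from the fact that the Schr\"odinger maximal estimate holds below the Sobolev exponent $\frac12$. This was first shown in all dimensions by Bourgain \cite{Bo}, and we use the estimate of Du and Zhang \cite{DZ}. The endpoint $q=2$ is reached by adding the weight to the equation as a damping term.

In Section \ref{sec:red} we show that $g$ is Lipschitz in harmonic coordinates, and reduce matters to a model operator. Section \ref{sec:phase} introduces the phase function, the mollified symbols and the weights, and Section \ref{sec:pack} the wave packets. Section \ref{sec:disp} proves dispersive estimates for the mollified operators on short time intervals. Section \ref{sec:flow} proves the weighted estimates and removes the mollification. Section \ref{sec:ex} contains the examples.

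\section{Preliminaries and reduction to the model operator}\label{sec:red}

In this section we extract from \eqref{hyp} the regularity of distance functions and of the metric. We then reduce Theorems \ref{thm:str} and \ref{thm:sq} to an estimate for a first order operator on $\R^d$. We may dilate $g$ by a factor depending on $d,\kappa,i_0$, and by iteration it suffices to treat one small $T$.

\subsection{Distance functions and harmonic coordinates}
Let $\rr=\dist(y,\cdot)$, let $\gamma$ be a unit speed geodesic issuing from $y$, and let $S=\nabla^2\rr$ along $\gamma$. Then $(\operatorname{tr}S)'+|S|^2+\Ric(\dot\gamma,\dot\gamma)=0$. Multiply by $f^2$, where $f\in C_c^1((0,\inj(M)))$, integrate by parts, and use $2|ff'\operatorname{tr}S|\le\frac12f^2|S|^2+2df'^2$. This gives
\begin{equation}\label{ricc}
\int\bigl(|S|^2+(\Ric+\kappa g)(\dot\gamma,\dot\gamma)\bigr)f^2\le4d\int f'^2+2\kappa\int f^2 .
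\end{equation}

By Anderson and Cheeger \cite{AC}, for $p>d$ and $\e>0$ there is $r_0=r_0(d,p,\e,\kappa,i_0)>0$ such that each ball of radius $r_0$ carries harmonic coordinates with $|g-\I|+r_0^{1-d/p}\|\p g\|_{L^p}\le\e$. Let $L\ge2000$ be a constant, fixed in Section \ref{sec:phase}. After a dilation we may assume that $\kappa=1$, that $\inj(M)\ge4L$, and that each point is the center of a harmonic chart $B_{200}\subset\R^d$ with $|g-\I|\le10^{-2}$ and $\|\p g\|_{L^{4d}}\le1$. In particular $g\in C^{3/4}$. Put $\Ric^+=\Ric+g\ge0$.

\begin{lemma}\label{lem:tube}
Suppose $L/2\le\dist(y,0)\le2L$. Let $\Phi_t$ be the flow of $\nabla\rr$, and let $e=|\nabla^2\rr|^2+\Ric^+(\nabla\rr,\nabla\rr)$. Then $\|\p\rr\|_{C^{1/2}(B_{50})}\ls1$, and for $x\in B_{50}$ and $0<\rho\le1$,
\begin{equation}\label{tube}
\int_{-1}^1\fint_{B(\Phi_tx,\rho)}e\;dx'\,dt\ls1,\qquad
\fint_{B(x,\rho)}\bigl(|\p^2\rr|^2+|\Ric^+|\bigr)\ls\rho^{-1}.
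\end{equation}
\end{lemma}

\begin{proof}
By \eqref{ricc}, $\int_{-1}^1e(\Phi_tx')\,dt\ls1$ for $x'\in B_{100}$. Since $D\Phi_t$ solves the linear equation with coefficient $S$, the maps $\Phi_t$, $|t|\le1$, are uniformly bilipschitz. Thus $B(\Phi_tx,\rho)$ is contained in $\Phi_t\bigl(B(x,C\rho)\cap B_{100}\bigr)$, and the first bound follows by changing variables.

Restricting to $|t|\ls\rho$ gives $\fint_{B(x,\rho)}e\ls\rho^{-1}$. As $|\p^2\rr|\ls|\nabla^2\rr|+|\p g|$, the same bound holds for $|\p^2\rr|^2$, and Morrey's lemma gives $\p\rr\in C^{1/2}$. Finally, choose $d$ such distance functions with orthonormal gradients at $x$. Their gradients form a uniformly nondegenerate frame on a ball of fixed radius, and there $|\Ric^+|\ls\sum_i\Ric^+(\nabla\rr_i,\nabla\rr_i)$.
\end{proof}

\begin{lemma}\label{lem:lip}
We have $|\p g|\ls1$ on $B_1$.
\end{lemma}

\begin{proof}
Let $\fg=\sqrt{\det g}\,g^{-1}$. In harmonic coordinates $\p_a\fg^{ab}=0$, and by \cite{DK}
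\begin{equation}\label{ell}
g^{ab}\p_a\p_bg_{ij}=-2\Ric_{ij}+O(|\p g|^2).
\end{equation}
We first show that, uniformly in $x_0\in B_2$,
\begin{equation}\label{kato}
\int_{B(x_0,1)}|\Ric(x)|\,|x-x_0|^{1-d}\,dx\ls1 .
\end{equation}
After an affine change of coordinates, $x_0=0$ and $g(0)=\I$. Put $\omega=x/|x|$. By \eqref{tube}, $|\Ric|\,|x|^{\frac32-d}$ has bounded integral, so relative errors of size $|x|^{1/2}$ can be ignored.

Each geodesic through $0$ is an integral curve of some $\nabla\rr$ as in Lemma \ref{lem:tube}. Hence $\Ric^+(\dot\gamma,\dot\gamma)$ has bounded integral along it, and $\dot\gamma=\omega+O(|x|^{1/2})$. Geodesic polar coordinates and Bishop's inequality now give
\begin{equation}\label{radial}
\int_{B_3}|\Ric(\omega,\omega)|\,|x|^{1-d}\,dx\ls1 .
\end{equation}
The other components are recovered from the Bianchi identity, in the form used by Landau and Lifshitz. Let
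$$
T^{ij}=\p_a\p_b(\fg^{ab}\fg^{ij}-\fg^{ai}\fg^{bj})=\fg^{ab}\p_a\p_b\fg^{ij}-\p_b\fg^{ai}\,\p_a\fg^{bj}.
$$
Antisymmetry in $(b,i)$ shows that $\p_iT^{ij}=0$. By \eqref{ell},
$$
T^{ij}=\det g\,(2\Ric^{ij}-\mathrm{Scal}\,g^{ij})+O(|\p g|^2).
$$
Pair the identity $\p_iT^{ij}=0$ with $\zeta(x)|x|^{1-d}x_j$, where $0\le\zeta\in C_c^\infty(B_3)$ equals $1$ on $B_2$. We have
$$
(2\Ric_{ij}-\mathrm{Scal}\,\delta_{ij})\,\p_i(|x|^{1-d}x_j)=|x|^{1-d}\bigl(\mathrm{Scal}-2(d-1)\Ric(\omega,\omega)\bigr),
$$
and $|\p g|^2|x|^{1-d}$ has bounded integral because $|\p g|^2\in L^{2d}$. So \eqref{radial} bounds $\int\zeta\,\mathrm{Scal}\,|x|^{1-d}$. Since $|\Ric|\ls\mathrm{Scal}+d+1$, this proves \eqref{kato}.

Now write \eqref{ell} as $\p_a(\fg^{ab}\p_bg_{ij})=f_{ij}$, where $f_{ij}$ obeys the bound \eqref{kato}. For H\"older coefficients the Green function of a ball satisfies $|\p_xG(x,x')|\ls|x-x'|^{1-d}$ by \cite[Theorem 3.3]{GW}; if $d=2$, add a dummy variable. Together with the interior gradient estimate for the homogeneous equation, this proves the lemma.
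\end{proof}

Given $\e>0$, a further dilation now provides a harmonic chart $B_{4L}$ centered at any point, with
\begin{equation}\label{norm}
|g-\I|+|\p g|\le\e,\qquad\Ric\ge-\e^4g,\qquad\inj(M)\ge10\e^{-2}.
\end{equation}
When $g$ is used as a coefficient on $\R^d$, we extend it from $B_{20}$ so that it remains Lipschitz and close to $\I$.

\subsection{The model operator}
Let $G_j=\{(x,\xi):|x|\le j,\ 8^{-j}\le|\xi|\le8^j\}$. For $j\le12$, fix a smooth cutoff $0\le\chi_j\le1$ that equals $1$ near $G_j$ and is supported in the interior of $G_{j+1}$. Write $b^w=b^w(x,hD)$ for the Weyl quantization, and put
$$
p(x,\xi)=(g^{ij}(x)\xi_i\xi_j)^{1/2},\qquad a=\chi_{12}\,p,\qquad P=h^{-1}a^w .
$$
Let $Y$ denote either of the norms
$$
\|u\|_Y^2=\sum_{i=1,2}h^{2s_i}\|u\|^2_{L^{q_i}_tL^{r_i}_x},\qquad\|u\|_Y=h^{s_d}\|u\|_{L^{q_d}_xL^2_t},
$$
where the triples $(s_i,q_i,r_i)$ are sharp. Let $Y'$ be the dual norm. All exponents in $Y$ are at least $2$, so for disjoint time intervals $I$,
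\begin{equation}\label{add}
\sum_I\|\mathbf 1_IF\|_{Y'}^2\le\|F\|_{Y'}^2 .
\end{equation}

\begin{theorem}\label{thm:model}
Let $RF(t)=\int_0^te^{-i(t-t')P}F(t')\,dt'$. There is $T>0$ such that $\|\chi_1^wR\chi_1^wF\|_Y\ls\|F\|_{Y'}$ on $[0,T]$, uniformly for small $h$.
\end{theorem}

By $TT^*$ this includes the bound $\|\chi_1^we^{-itP}f\|_Y\ls\|f\|$. Here and below $\|\cdot\|$ is the $L^2$ norm in $x$.

\subsection{Reduction to the model operator}
We deduce the main results from Theorem \ref{thm:model}. Take a boundedly overlapping family of charts whose balls $B_{1/2}$ cover $M$. Let $\zeta\in C_c^\infty(B_1)$ equal $1$ on $B_{1/2}$.

For symbols that are Lipschitz in $x$, and smooth and compactly supported in $\xi$, Schur's test gives $b_1^wb_2^w=(b_1b_2)^w+O(h)$ and $b^w=b(x,hD)+O(h)$ on $L^2$. The first identity also holds if one factor is a Lipschitz function of $x$. We claim that, for $m\in C_c^\infty((\frac14,4))$,
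\begin{equation}\label{fc}
\zeta\,m(h\Lambda)=m(p)^w\zeta+O_{L^2\to L^2}(h).
\end{equation}
As in \cite{BGT}, put $b_z=(p^2-z)^{-1}$ for bounded nonreal $z$. Write $\Delta_g$ as $\p_ig^{ij}\p_j$ plus bounded first order terms, and commute $g^{ij}$ past $b_z(x,hD)hD_i$ by Schur's test. The result is
$$
\|b_z(x,hD)\zeta(h^2\Lambda^2-z)u-\zeta u\|\ls h|\operatorname{Im}z|^{-C}\bigl(\|u\|_{L^2(B_2)}+\|h\nabla u\|_{L^2(B_2)}\bigr).
$$
Applying this to $(h^2\Lambda^2-z)^{-1}u$ in the Helffer--Sj\"ostrand formula gives \eqref{fc}. It also shows that the errors are square summable over the charts, and the same will be true of all errors below.

Next we show that, for $m\in C_c^\infty((\frac12,2))$ and with $Y$ taken over $[0,T]\times M$,
\begin{equation}\label{dyad}
\|m(h\Lambda)e^{-it\Lambda}f\|_Y\ls\|f\|,\qquad
\Bigl\|\int_0^tm(h\Lambda)e^{-i(t-t')\Lambda}F\,dt'\Bigr\|_Y\ls\|F\|_{Y'}.
\end{equation}
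The second bound is needed only for the Strichartz norms. We use the heat kernel estimate $\|e^{h^2\Delta_g}\|_{L^r\to L^{r_1}}\ls h^{-d(1/r-1/r_1)}$, valid for $r\le r_1$ and $h\le1$ by \cite{LY}.

Write $m(h\Lambda)F=m_1(h\Lambda)F_1$ with $F_1=e^{h^2\Delta_g}F$. Then $\|F_1\|_{Y'}+h\|F_1\|_{L^1_tL^2_x}\ls\|F\|_{Y'}$. Let $u$ be either function in \eqref{dyad}, with $F=0$ in the first case. By \eqref{fc},
$$
(\p_t+iP)\zeta u=\chi_1^w\,m_1(p)^w\zeta F_1+O_{L^2}\bigl(\|u\|+h\|F_1\|\bigr).
$$
The operator $m_1(p)^w$ is bounded on every $L^r$. So Theorem \ref{thm:model} and Duhamel's formula control $\chi_1^w\zeta u$ in $Y$.

The remainder $(1-\chi_1^w)\zeta u$ is $O(h\|u\|)$ in $L^2$, by \eqref{fc}. It is also $O(h\|u\|)$ in semiclassical $H^2$, as we see by commuting with $h^2g^{ij}\p_i\p_j$ and applying the $L^2$ bound to $h^2\Delta_gu$. For sharp triples $d(\frac12-\frac1r)\le\frac d{d-1}\le2$, so Sobolev embedding bounds the remainder in $Y$ by $h^{1/2}\sup_t\|u\|$. The same holds for the squarefunction norm.

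Summing over the charts gives the first bound in \eqref{dyad}. Its dual gives $\sup_t\|u\|\ls\|F\|_{Y'}$, and the second bound follows. The constants involve finitely many derivatives of $m$. Non-sharp triples follow from sharp ones with the same $q$, by factoring out $e^{h^2\Delta_g}$.

To sum over frequencies, let $\mathfrak m(\sigma)=\sigma^2e^{-\sigma^2}$. By Stein's theorem \cite{St}, for $1<r<\infty$ the $L^r$ norm of $\bigl(\int_0^\infty|\mathfrak m(h\Lambda)f|^2\frac{dh}h\bigr)^{1/2}$ is comparable to that of $f$, modulo $\ker\Lambda$. The constants do not depend on $M$. If $m$ is a dyadic cutoff, then $\mathfrak m(h\Lambda)\mathfrak m(h'\Lambda)m(2^{-k}\Lambda)$ is a multiplier of the type in \eqref{dyad} at frequency $2^k$. Its seminorms are $O\bigl(e^{-|\log2^kh|-|\log2^kh'|}\bigr)$. Since $q,r\ge2\ge\tilde q',\tilde r'$, Minkowski's inequality and Schur's test sum the bounds \eqref{dyad}. Bounded frequencies are handled by the heat kernel estimate, and the energy bounds follow by duality. This proves Theorem \ref{thm:str}.

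Now let $0\le\varsigma\in C_c^\infty((0,T))$ have integral $1$. Then $\mathbf 1_{[\lambda,\lambda+1]}(\Lambda)f=\int\varsigma(t)e^{it(\lambda-\Lambda)}f_1\,dt$, where $f_1$ has spectrum in $[\lambda,\lambda+1]$ and $\|f_1\|\ls\|f\|$. So \eqref{dyad} gives Corollary \ref{cor:cl} for $q=q_d$, and the heat kernel estimate gives it for $q>q_d$. Finally, for $\varsigma\in C_c^\infty(\R)$, Plancherel's theorem, Minkowski's inequality and the corollary give
$$
\|\varsigma(t)e^{-it\Lambda}f\|_{L^{q_d}_xL^2_t}\ls\|\hat\varsigma(\lambda+\Lambda)f\|_{L^2_\lambda L^{q_d}_x}\ls\|f\|_{H^{s_d}}.
$$
Theorem \ref{thm:sq} follows by Duhamel's formula.

\section{The phase function and the mollified symbols}\label{sec:phase}

In this section we build a solution of the eikonal equation from distance functions. We then mollify both it and the symbol $a$, and bound the resulting errors by weights that are integrable along geodesics.

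\subsection{The phase function}
Consider a geodesic segment of length at most $2L$. We apply \eqref{ricc} with $y$ on its backward extension, at distance $\e^{-2}$. By \eqref{norm}, this gives a symmetric solution $S$ of the Riccati equation with $\int|S|^2\ls\e^2$ on the segment. In a parallel normal frame let $Z'=SZ$, $Z(0)=\I$. The normal Jacobi fields vanishing at $0$ are then
$$
Z(t)\int_0^t(Z^{\mathsf T}Z)^{-1}v\,dt'=t\bigl(\I+O_L(\e)\bigr)v .
$$
Parallel transport is also $\I+O_L(\e)$ in our coordinates. Hence, for $x\in B_{20}$ and $|v|\le\frac32L$, the map $v\mapsto\exp_xv$ is within $O_L(\e)$ of $v\mapsto x+v$ in $C^1$.

For $|\omega|=1$ put $\rr_\omega(x)=\dist(x,-L\omega)-\dist(0,-L\omega)$. Then $\p_x\rr_\omega=-g(x)v/|v|_g$, where $v=\exp_x^{-1}(-L\omega)$. So $\p_x\rr_\omega-\omega$ and its $\omega$-derivative are $O(1/L)+O_L(\e)$ on $B_{20}$. With $\omega=\eta/|\eta|$, define on $\R^{2d}$
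$$
\Psi(x,\eta)=x\cdot\eta+\chi_{12}(x,\eta)\bigl(|\eta|\,\rr_\omega(x)-x\cdot\eta\bigr).
$$
We fix $L$ large and then $\e$ small, so that
\begin{equation}\label{nondeg}
|\p_x\Psi-\eta|+|\p_x\p_\eta\Psi-\I|\le\e_1,
\end{equation}
where $\e_1$ is as small as we please, depending on $d$ and the fixed cutoffs. The function $\p_x\Psi$ is uniformly $C^{1/2}$ in $x$. Also $a(x,\p_x\Psi)=|\eta|$ if $|x|\le12$ and $8^{-11}\le|\eta|\le8^{11}$.

For $z=(x,\eta)\in G_{11}$ and $|t|\le1$ let
$$
x_t=\exp_x\bigl(t\nabla\rr_\omega(x)\bigr),\qquad z_t=(x_t,\eta).
$$
Thus $x_t$ is an integral curve of $\nabla\rr_\omega=\p_\xi p(x,\p_x\Psi)$. The bounds on $\int|S|^2$ and on $\exp$ give
\begin{equation}\label{flow}
|x_t-x'_t-(x-x')|\ls|t|^{1/2}|x-x'|+|t|\,|\eta-\eta'| .
\end{equation}
They also show that, for fixed $x$, the map $t\omega\mapsto x_t$, $0\le t\le1$, is uniformly bilipschitz.

\subsection{Mollification}
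Let $\tau_0$ be a small constant, fixed in Section \ref{sec:disp}, and put $\mu_0=(h\tau_0)^{-1/2}$. A \emph{scale} is a number $\mu=2^j\mu_0\le1/h$ with $j\ge0$. We set
$$
\tau=\tau_\mu=(h\mu^2)^{-1}\le\tau_0,\qquad\delta=h\mu\le1,\qquad\text{so that}\quad\mu\tau\delta=1 .
$$
Fix an even real Schwartz function $\psi$ whose Fourier transform has compact support and equals $1$ near $0$. Let $a_\mu$ and $\Psi_\mu$ be the convolutions of $a$ and $\Psi$ in $x$ with $\psi_\mu=\mu^d\psi(\mu\,\cdot)$, and let $P_\mu=h^{-1}a_\mu^w$. By Lemma \ref{lem:lip},
$$
|\p_x^\alpha\p_\xi^\beta a_\mu|\ls\mu^{\max(|\alpha|-1,0)} .
$$
With $E_\mu=\mu^d\la\mu x\ra^{-d-1}$ and $\xi^\sharp=g^{-1}\xi$, define by convolution in $x$
$$
w_\mu(x,\xi)=1+E_\mu*\bigl(\chi_{12}\Ric^+(\xi^\sharp,\xi^\sharp)\bigr),\qquad
\sigma_\mu(x,\eta)^2=1+E_\mu*|\p_x^2\Psi|^2 .
$$
Put also $W_\mu(z)=w_\mu(x,\p_x\Psi(z))$ and $\bar\sigma_\mu=\sum_{j\ge0}2^{-j}\sigma_{2^j\mu}$.

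The kernel $E_\mu$ is dominated by a summable combination of averages over balls. So \eqref{tube} gives $\sigma_\mu^2+\bar\sigma_\mu^2\ls\mu$ and $|\p_\xi^\beta w_\mu|\ls\mu$. Since $w_\mu\ge0$, it follows that
\begin{equation}\label{temp}
w_\mu(x',\xi')\ls\la\mu(x-x')\ra^{d+1}\bigl(w_\mu(x,\xi)+\mu|\xi-\xi'|^2\bigr).
\end{equation}
Thus $W_\mu$ and $\sigma_\mu$ change by a factor at most $C\la\mu(x-x')\ra^{d+2}$ when $x$ is replaced by $x'$. Poincar\'e's inequality and telescoping give
\begin{equation}\label{psimu}
|\p_x^\alpha\Psi_\mu|\ls\mu^{|\alpha|-2}\sigma_\mu\quad(|\alpha|\ge2),\qquad|\p_x\Psi_\mu-\p_x\Psi|\ls\mu^{-1}\bar\sigma_\mu .
\end{equation}

\begin{lemma}\label{lem:xray}
For $z\in G_{11}$ we have $\int_{-1}^1(W_\mu+\bar\sigma_\mu^2)(z_t)\,dt\ls1$.
\end{lemma}

\begin{proof}
It suffices to replace $E_\mu$ by the average over a ball of radius $\rho\le1$, and to find a bound independent of $\rho$. For $\sigma_\mu^2$ this is \eqref{tube}, and the bound for $\bar\sigma_\mu^2$ follows. For $W_\mu$, let $\xi=\p_x\Psi(z_t)$. On $B(x_t,\rho)$ we have $\xi^\sharp=|\eta|\nabla\rr_\omega+O(\rho^{1/2})$. Since $\Ric^+\ge0$,
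$$
\Ric^+(\xi^\sharp,\xi^\sharp)\ls\Ric^+(\nabla\rr_\omega,\nabla\rr_\omega)+\rho\,|\Ric^+| .
$$
Now apply the two bounds in \eqref{tube}.
\end{proof}

\begin{lemma}\label{lem:eik}
For $|x|\le11.5$ and $8^{-11}\le|\eta|\le8^{11}$,
$$
\bigl|\p_x^\alpha\bigl(a_\mu(x,\p_x\Psi_\mu)-|\eta|\bigr)\bigr|\ls\mu^{|\alpha|-2}\sigma_\mu^2 .
$$
\end{lemma}

\begin{proof}
Up to $O(\mu^{-\infty})$ we may replace $|\eta|$ by $\psi_\mu*a(\cdot,\p_x\Psi)$. Fix $x_0$, put $\xi_0=\p_x\Psi_\mu(x_0)$, and let
$$
\tilde a(x,\xi)=a(x,\xi)-a(x,\xi_0)-\p_\xi a(x_0,\xi_0)\cdot(\xi-\xi_0).
$$
The subtracted terms commute with mollification, so the quantity to be estimated is $\tilde a_\mu(x,\p_x\Psi_\mu)-\psi_\mu*\tilde a(\cdot,\p_x\Psi)$.

We have $|\tilde a|\ls|x-x_0|^2+|\xi-\xi_0|^2$, so Poincar\'e's inequality bounds the derivatives of the second term at $x_0$. For the first term use the chain rule and \eqref{psimu}. At $(x_0,\xi_0)$ we have $\p_x^\alpha\tilde a_\mu=0$ and $|\p_x^\alpha\p_\xi\tilde a_\mu|\ls\mu^{|\alpha|-1}$, while the terms with $k\ge2$ derivatives in $\xi$ carry a factor $(\sigma_\mu/\mu)^k$.
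\end{proof}

Let $\cA_\mu$ be the class of real symbols, supported in a fixed compact set of $\xi$, such that
$$
|\p_x^\alpha\qq|\ls\mu^{|\alpha|}w_\mu,\qquad|\p_x^\alpha\p_\xi^\beta\qq|\ls\mu^{|\alpha|+1}.
$$
Taylor's formula on a $\xi$-ball of radius $(w_\mu/\mu)^{1/2}$, together with \eqref{temp}, shows that then $|\p_x^\alpha\p_\xi\qq|\ls\mu^{|\alpha|}(\mu w_\mu)^{1/2}$. Note that $\chi_3w_\mu\in\cA_\mu$.

\begin{lemma}\label{lem:diff}
We have $P_{2\mu}-P_\mu=\tau\qq_\mu^w$, where $\qq_\mu=\mu^2(a_{2\mu}-a_\mu)\in\cA_\mu$.
\end{lemma}

\begin{proof}
The second bound in the definition of $\cA_\mu$ holds because $a$ is Lipschitz. For the first, \eqref{ell} gives
$$
g^{jk}\p_j\p_ka=\chi_{12}\,p^{-1}\Ric(\xi^\sharp,\xi^\sharp)+O(1).
$$
Fix $x$ and write $\mu^2(\psi_{2\mu}-\psi_\mu)=g^{jk}(x)\p_j\p_k\Gamma_\mu$, where $\Gamma_\mu=\mu^d\Gamma(\mu\,\cdot)$ and $\Gamma$ lies in a bounded set of Schwartz functions. Then
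$$
\p_x^\alpha\qq_\mu(x,\xi)=\int(\p^\alpha\Gamma_\mu)(x-x')\,g^{jk}(x)\,\p_j\p_ka(x',\xi)\,dx'.
$$
Replacing $g^{jk}(x)$ by $g^{jk}(x')$ costs $O(\mu^{|\alpha|})$, after one integration by parts. What remains is $O(\mu^{|\alpha|}w_\mu)$.
\end{proof}

Let $\mathcal S_\mu$ be the class of symbols with $|\p_x^\alpha\p_\xi^\beta b|\ls\mu^{|\alpha|}$. In the variable $\mu x$ these have the standard semiclassical calculus \cite{Zw}, with Planck constant $\delta$. In particular, the Fefferman--Phong inequality \cite{FP} states that $b^w\ge-C\delta^2$ if $0\le b\in\mathcal S_\mu$. Apply it to $\mu^{-1}\chi_3w_\mu$, to $\mu^{-1}\chi_3(Cw_\mu\pm\qq_\mu)$ and to $\mu^{-1}\chi_3(Cw_{2\mu}-w_\mu)$. Since $\mu\delta^2=\delta/\tau$, for a large constant $C_1$ the operator
$$
\cW_\mu=(\chi_3w_\mu)^w+C_1\delta/\tau
$$
is positive and satisfies
\begin{equation}\label{dom}
|\la(\chi_3\qq_\mu)^wu,u'\ra|^2\ls\la\cW_{2\mu}u,u\ra\,\la\cW_\mu u',u'\ra,\qquad\|\cW_\mu\|\ls\mu .
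\end{equation}

\section{Wave packets}\label{sec:pack}

In this section we construct wave packets at a fixed scale $\mu$, and compute the action of our operators on them. On phase space we use the norm $|z|=\mu|x|+|\eta|/\delta$ and the measure $dz=h^{-d}dx\,d\eta$. By \eqref{flow}, the maps $z\mapsto z_t$ are uniformly bilipschitz for $|t|\le\tau$. Put $\kk(z)=\la z\ra^{-10d}$.

A \emph{packet of order $m$} at $z=(x,\eta)$ is a function $\phi=\mu^{d/2}e^{i\Psi_\mu(\cdot,\eta)/h}b$ such that
$$
|\p^\alpha b(x')|\le\mu^{|\alpha|}\la\mu(x'-x)\ra^{-m},\qquad|\alpha|\le m .
$$
A \emph{packet} is a function that, for every $m$, is a bounded multiple of a packet of order $m$. The bounds are always uniform in all parameters. Each estimate below involves only finitely many orders, so it also holds for packets of sufficiently large finite order. Fix a large $m_0$ and define
$$
\cM u(z)=\sup\{|\la u,\phi\ra|:\phi\text{ is a packet of order $m_0$ at }z\}.
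$$

\begin{lemma}\label{lem:frame}
Packets at $z$ and $z'$ satisfy $|\la\phi_z,\phi_{z'}\ra|\ls\kk(z-z')$. Consequently $\|\int c(z)\phi_z\,dz\|\ls\|c\|_{L^2}$ and $\|\cM u\|_{L^2}\ls\|u\|$. Every $u\in L^2$ can be written
\begin{equation}\label{repro}
u=\int\cM u(z)\,\phi_z\,dz,
\end{equation}
where the $\phi_z$ are packets, depending on $u$, supported in $B(x,1/\mu)$.
\end{lemma}

\begin{proof}
By \eqref{nondeg}, the gradient of $\Psi_\mu(\cdot,\eta)-\Psi_\mu(\cdot,\eta')$ has length comparable to $|\eta-\eta'|$, and its derivatives of order $k$ are $O(\mu^k|\eta-\eta'|)$. Integration by parts gives the first bound. Schur's test and duality give the next two.

Write $\Psi_\mu(x',\eta)-\Psi_\mu(x'',\eta)=(x'-x'')\cdot\Xi$, where $\Xi$ is the mean of $\p_x\Psi_\mu$ over the segment from $x''$ to $x'$. By \eqref{nondeg}, $\eta\mapsto\Xi$ is a diffeomorphism of $\R^d$. Its Jacobian $\mathcal J$ satisfies $|\p^\alpha_{x',x''}\mathcal J|\ls\mu^{|\alpha|}$. Take a real $\vartheta\in C_c^\infty(B_1)$ with $\|\vartheta\|=1$. By Fourier inversion in $\Xi$, the kernel of the identity is
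$$
(2\pi)^{-d}\int\mu^d\,e^{i(\Psi_\mu(x',\eta)-\Psi_\mu(x'',\eta))/h}\,\mathcal J\,\vartheta(\mu(x'-x))\,\vartheta(\mu(x''-x))\,dz .
$$
Integrate against $u(x'')$. For each $z$, the resulting amplitude has $x'$-derivatives of order $k$ bounded by $C_k\mu^k\cM u(z)$. This is \eqref{repro}.
\end{proof}

In particular, $|\la u,\phi\ra|\ls(\kk*\cM u)(z)$ whenever $\phi$ is a packet at $z$ of a certain order, and that order does not depend on $m_0$. This will let us recover lost derivatives.

\begin{lemma}\label{lem:act}
Let $\phi=\mu^{d/2}e^{i\Psi_\mu/h}b$ be a packet at $z$. In each statement $\tilde\phi$ is a packet at $z$.
\begin{enumerate}
\item If $z\in G_{11}$, then
$$
\bigl(P_\mu-|\eta|/h\bigr)\phi=\mu^{d/2}e^{i\Psi_\mu/h}\bigl(-iv\cdot\p b-\tfrac h2\HH:\p^2b\bigr)+e(z)\tilde\phi .
$$
Here $v=\p_\xi p$ and $\HH=\p_\xi^2p$ are evaluated at the point $(x,\p_x\Psi(z))$, and $e=\bar\sigma_\mu+\tau\bar\sigma_\mu^2+\delta/\tau$.
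\item If $\qq\in\cA_\nu$ and $\nu\le\mu$, then $\qq^w\phi=(W_\nu(z)+\delta/\tau)\tilde\phi$.
\item If $\qq\in\mathcal S_\mu$ is supported in $\operatorname{supp}\chi_j$, then $\qq^w\phi=\tilde\phi$. If also $z\notin G_{j+1}$, then $\qq^w\phi=\delta^N\la\eta\ra^{-N}\tilde\phi$ for every $N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\check\qq(x,y)$ be the inverse Fourier transform of $\qq$ in $\xi$. The amplitude of $\qq^w\phi$ at $x'$ is
$$
\int\check\qq(x'-\tfrac h2y,y)\,e^{-iy\cdot\p_x\Psi_\mu(x')}\,e^{i\Theta}\,b(x'-hy)\,dy,
$$
where $h\Theta=\Psi_\mu(x'-hy)-\Psi_\mu(x')+hy\cdot\p_x\Psi_\mu(x')$. By \eqref{psimu}, $\Theta=O(h\sigma_\mu)$. In this proof a bound $O(A)$ permits polynomial growth in $y$ and $\mu(x'-x)$, and a factor $\mu$ for each derivative in $x'$. We expand in powers of $hy$. A factor $y^\alpha$ then produces $(i\p_\xi)^\alpha\qq$ evaluated at $(x',\p_x\Psi_\mu(x'))$.

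(1) Take $\qq=a_\mu$. Removing the shift $\frac h2y$ and the factor $e^{i\Theta}$ costs $O(h\sigma_\mu)$. Expanding $b$ leaves
$$
a_\mu b-ih\,\p_\xi a_\mu\cdot\p b-\tfrac{h^2}2\,\p_\xi^2a_\mu:\p^2b+O(\delta^3).
$$
By Lemma \ref{lem:eik}, replacing $a_\mu$ by $|\eta|$ costs $O(\mu^{-2}\sigma_\mu^2)$. By \eqref{psimu}, replacing $\p_\xi a_\mu$ and $\p^2_\xi a_\mu$ by $v$ and $\HH$ costs $O(h\bar\sigma_\mu)$. Where $|x'|>11.5$ the packet is $O(\mu^{-\infty})$. Now divide by $h$.

(2) Let $W=W_\nu(z)$. We use \eqref{temp}, the bounds defining $\cA_\nu$, and $\sigma_\mu+\bar\sigma_\mu\ls\mu^{1/2}$. By the chain rule, the term $\qq b$ is $O(W)$, and the two terms of first order in $hy$ are $O(\delta(\mu W)^{1/2})$. The second order remainder is $O(\mu\delta^2)$, and $e^{i\Theta}-1$ contributes $O(\delta\mu^{1/2})$. Each of these is $O(W+\mu\delta^2)$, since $W\ge1$.

(3) Expand to order $N$; the remainder is $O(\delta^N)$. If $z\notin G_{j+1}$, then by \eqref{nondeg} the other terms vanish unless $|x'-x|\gtrsim1$, and there $b=O(\mu^{-\infty})$. For large $\eta$ the phase is $x'\cdot\eta$, and integration by parts in $y$ gives the decay in $\eta$.
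\end{proof}

Put $\Omega=\mathbf 1_{G_4}W_\mu+\delta/\tau$. By parts (2) and (3), $\cW_\mu\phi_z=\Omega(z)\tilde\phi_z$. Since $\cW_\mu$ is symmetric,
$$
|\la\cW_\mu\phi_z,\phi_{z'}\ra|\ls\min\bigl(\Omega(z),\Omega(z')\bigr)\,\kk(z-z').
$$
Schur's test therefore gives
\begin{equation}\label{schur}
\la\cW_\mu u,u\ra\ls\int\Omega\,|c|^2\,dz\qquad\text{if}\quad u=\int c(z)\phi_z\,dz .
\end{equation}

\section{Dispersive estimates for the mollified operators}\label{sec:disp}

In this section we prove the analogue of Theorem \ref{thm:model} at a scale $\nu$, on time intervals of length comparable to $\tau_\nu$. We allow a damping term, and set
$$
\cL=P_\nu-i\beta\cW_\nu,\qquad\beta\in\{0,\beta_0\}.
$$
Then $e^{-it\cL}$ is a contraction for $t\ge0$. We analyze it with packets at each scale $\mu\ge\nu$, on the interval $I=[0,c_0\tau]$, where $\tau=\tau_\mu$. For $z\in G_{10}$ let
$$
u^*(z)=\sup_{t\in I}\cM(u(t))(z_t),\qquad F^*(z)=\int_I\cM(F(t))(z_t)\,dt,
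$$
and extend both functions by zero.

\begin{lemma}\label{lem:prop}
If $c_0,\beta_0,\tau_0>0$ are small enough and $(\p_t+i\cL)u=F$ on $I$, then
$$
u^*\ls n+\kk*n+\mathcal E\quad\text{on }G_8,\qquad n=\cM(u(0))+F^*,
$$
where $\|\mathcal E\|_{L^2}+\|\mathcal E\|_{L^\infty}\ls\delta^{5d}\sup_I\|u(t)\|$.
\end{lemma}

\begin{proof}
Let $z\in G_{10}$ and $t_1\in I$. Given a packet of order $m_0$ at $z_{t_1}$ with amplitude $b$, put
$$
\phi(t)=\mu^{d/2}e^{i(\Psi_\mu-(t-t_1)|\eta|)/h}\,b(\cdot-x_t+x_{t_1}).
$$
This is a packet of order $m_0$ at $z_t$. By Lemma \ref{lem:diff}, $P_\nu=P_\mu-\sum_{\nu\le\nu'<\mu}\tau_{\nu'}\qq_{\nu'}^w$. Since $\dot x_t=v(z_t)$, Lemma \ref{lem:act} gives $(\p_t+i\cL^*)\phi(t)=\ell(z_t)\tilde\phi(t)$, where
$$
\ell=\tau^{-1}+e+\sum_{\nu\le\nu'<\mu}\tau_{\nu'}W_{\nu'}+\beta W_\nu\ls\mu .
$$
By Lemma \ref{lem:xray}, $\int_I\ell(z_t)\,dt\ls c_0+\tau_0^{1/2}+\beta_0$. Differentiating $\la u,\phi\ra$ in $t$, we obtain
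$$
u^*(z)\le n(z)+C\int_I\ell(z_t)\,\bigl(\kk*\cM(u(t))\bigr)(z_t)\,dt .
$$
The image of $G_{10}$ under $z\mapsto z_t$ contains $G_9$. On that image we change variables in the convolution. The result is $u^*\le n+n_1+\e_2\,\kk*u^*$, where $\e_2$ is as small as we please, and for $z\in G_{10}$
$$
n_1(z)=C\mu\int_I\int_{z'\notin G_9}\kk(z_t-z')\,\cM(u(t))(z')\,dz'\,dt .
$$
Since $u^*$ is bounded and $\kk*\kk\ls\kk$, iteration gives $u^*\ls(n+n_1)+\kk*(n+n_1)$.

The function $\kk*n_1$ is bounded by the same expression as $n_1$. If $z\in G_8$ and $z'\notin G_9$, then $|z_t-z'|\gtrsim\delta^{-1}$. As $\mu|I|\le\delta^{-1}$, Young's inequality gives the bound for $\mathcal E=n_1+\kk*n_1$ on $G_8$.
\end{proof}

\begin{theorem}\label{thm:short}
Let $R_\cL F(t)=\int_0^te^{-i(t-t')\cL}F\,dt'$. On $[0,\frac12c_0\tau_\nu]$ we have $\|\chi_1^wR_\cL\chi_1^wF\|_Y\ls\|F\|_{Y'}$.
\end{theorem}

\begin{proof}
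Let $\mu\ge\nu$ and $\frac18c_0\tau\le t\le c_0\tau$. Apply Lemma \ref{lem:prop} to $e^{-it\cL}\phi_z$ with $z\in G_2$, and then use \eqref{repro} and Lemma \ref{lem:act}(3). This gives
\begin{equation}\label{single}
|\chi_1^we^{-it\cL}\phi_z(x')|\ls\mu^{d/2}\bigl(\la\mu(x'-x_t)\ra^{-2d}+\delta^{2d}\bigr).
\end{equation}
Let $f_y$ be $\chi_1^w$ applied to the Dirac mass at $y$. By Lemma \ref{lem:act}(3), $\cM f_y(z)\ls\mu^{d/2}\la\mu(x-y)\ra^{-10d}$, with an additional factor $\delta^N\la\eta\ra^{-N}$ off $G_2$. Expand $f_y$ by \eqref{repro}, and use \eqref{single} and \eqref{flow}. We find that the kernel $K_t$ of $\chi_1^we^{-it\cL}\chi_1^w$ satisfies
\begin{equation}\label{kernel}
|K_t(x',y)|\ls h^{-d}\int_{8^{-2}\le|\eta|\le8^2}\bigl(\la\mu(x'-y_t)\ra^{-2d}+\delta^{2d}\bigr)\,d\eta,
\end{equation}
where $y_t$ is the flow of $(y,\eta)$. If $|y|>3$, only the term $\delta^{2d}$ is present. Since $t\omega\mapsto y_t$ is bilipschitz, the integral is $O((\mu t)^{1-d})=O(\delta^{d-1})$. For $t\ls h$ we use the trivial bound $h^{-d}$. Hence
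$$
|K_t|\ls h^{-d}\la t/h\ra^{-\frac{d-1}2},\qquad0\le t\le c_0\tau_\nu .
$$

By the dilation theorem of Sz.-Nagy \cite{SF}, there is a unitary group $\cU(t)$ on a Hilbert space containing $L^2$ such that $\Pi\,\cU(t)|_{L^2}=e^{-it\cL}$ for $t\ge0$. Here $\Pi$ is the projection onto $L^2$. Put $V(t)=\chi_1^w\Pi\,\cU(t)$ on our time interval, and $V(t)=0$ elsewhere. Then $V(t)V(t')^*$ has kernel $K_{t-t'}$ for $t\ge t'$. After rescaling by $h$, the theorem of Keel and Tao \cite[Theorem 1.2]{KT} gives the result for the Strichartz norms.

For the squarefunction norm write $q=q_d$. By Plancherel's theorem in $t$ and Minkowski's inequality, it suffices to bound
$$
\cT=\int_0^\infty\varsigma_0(t/\tau_\nu)\,e^{it\lambda}\chi_1^we^{-it\cL}\chi_1^w\,dt
$$
from $L^{q'}$ to $L^q$ by $Ch^{-2/q}$, uniformly in $\lambda\in\R$. Here $\varsigma_0\in C_c^\infty((-c_0,c_0))$ equals $1$ on $[0,\frac12c_0]$. Split $\cT=\sum_{\mu\ge\nu}\cT_\mu$, using smooth cutoffs $\varsigma(t/\tau_\mu)$ with $\varsigma$ supported in $[\frac18c_0,c_0]$, and a last piece where $t\ls h$.

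For $z\in G_2$, Lemma \ref{lem:act} gives $\cL\phi_z=h^{-1}|\eta|\phi_z+\mu\tilde\phi_z$. Also $\tau^{-1}\le\mu$. Two integrations by parts in $t$ therefore insert the factor $\la(|\eta|-h\lambda)/\delta\ra^{-2}$ into \eqref{kernel}. Integration in $|\eta|$ now gives $\delta$, and integration in $(t,\omega)$ gives $\mu^{-d}\tau^{1-d}=\mu^{-1}\delta^{d-1}$. So the kernel of $\cT_\mu$ is $O(h^{1-d}\delta^{d-1})$. Rescaling space and time by $h$, and writing $\rho=\tau/h$, we have
\begin{equation}\label{pieces}
\|\cT_\mu\|_{L^1\to L^\infty}\ls\rho^{-\frac{d-1}2},\qquad\|\cT_\mu\|_{L^2\to L^2}\ls\rho .
\end{equation}

We finish with the argument of Bak and Seeger \cite{BS}. It uses Bourgain's observation that geometric growth at one pair of exponents and geometric decay at another give a restricted weak type bound for the sum, at the pair where they balance. Thus \eqref{pieces} gives $\cT:L^{q',1}\to L^{q,\infty}$. The same holds with any smooth cutoff at any of our time scales in place of $\varsigma_0(t/\tau_\nu)$.

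Expanding $\|\int\varsigma(t/\tau)e^{it\lambda}\cU(t)\chi_1^wf\,dt\|^2$ produces $2\rho$ times the real part of the quadratic form of such an operator. Hence $\|\cT_\mu\|_{L^{q',1}\to L^2}\ls\rho^{1/2}$, and likewise for the adjoint. Balancing these bounds against the first one in \eqref{pieces} shows that $\cT$ is of restricted weak type at two distinct points of the line $\frac1{p_1}-\frac1{p_2}=\frac2{d+1}$. Their midpoint is $(\frac1{q'},\frac1q)$, so real interpolation gives $\cT:L^{q'}\to L^q$. Undoing the scaling gives the factor $h^{-2/q}$.
\end{proof}

\section{Energy flow estimates}\label{sec:flow}

In this section we estimate solutions of $(\p_t+iP_\mu)u=F$ in the seminorms
$$
[u]_I^2=\int_I\la\cW_\mu u,u\ra\,dt,
$$
and use the result to prove Theorem \ref{thm:model}. Write $R_\mu$ for the retarded solution operator of this equation. All of our arguments apply equally with time reversed. We begin with a standard bound on the speed of propagation in phase space.

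\begin{lemma}\label{lem:speed}
There is $T_0>0$ such that the following hold for $0\le t\le T_0$ and all $N$.
\begin{enumerate}
\item If $b_0,b_1\in\mathcal S_\mu$, $b_0$ is supported in $G_4$, and $b_1=0$ on $G_5$, then $\|b_1^we^{\pm itP_\mu}b_0^w\|\ls\delta^N$.
\item If $u=R_\mu\chi_1^wF$, and $b_1\in\mathcal S_\mu$ vanishes on $G_3$, then $\|b_1^wu(t)\|\ls\delta^N(\|u\|_{L^\infty_tL^2_x}+\|F\|_{Y'})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $j=4$ in (1) and $j=2$ in (2), and let $u$ be the solution in question. Take a smooth function $\rho$ that is $0$ on $G_j$ and $4$ off $G_{j+1}$. Then $|\{a_\mu,\rho\}|\le C_0$ uniformly in $\mu$, and we put $T_0=1/C_0$. Let $b=f(\rho-C_0t)$, where $f$ is smooth and nondecreasing, vanishes on $(-\infty,1]$, and equals $1$ on $[2,\infty)$.

In the calculus of $\mathcal S_\mu$, the operator $b^w(\p_tb^w\pm i[P_\mu,b^w])$ has an expansion in powers of $\delta$ supported in $\operatorname{supp}b$. Its principal symbol is $ff'\,(\pm\{a_\mu,\rho\}-C_0)\le0$. Also $b^wb_0^w=O(\delta^\infty)$ at $t=0$, and $b^w\chi_1^w$ is $O(h^\infty)$ from $Y'$ to $L^1_tL^2_x$. The sharp G\aa rding inequality therefore gives
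$$
\sup_t\|b^wu\|^2\ls\delta\,\sup_t\|\tilde b^wu\|^2
$$
up to terms of the claimed size. Here $\tilde b$ is defined like $b$, from a function that equals $1$ near $\operatorname{supp}f$ and vanishes on $(-\infty,\frac12]$. We iterate this bound, and finish by noting that $b_1^w=b_1^wb^w+O(\delta^\infty)$.
\end{proof}

We take $\tau_0\le T_0^2$.

\begin{lemma}\label{lem:unit}
Let $(\p_t+iP_\mu)u=F$ on $I=[0,\frac12c_0\tau]$, with $u(0)=f$.
\begin{enumerate}
\item If $F=\int_{G_8}c(t,z)\phi_{t,z}\,dz$, where $\phi_{t,z}$ is a packet at $z_t$, then $\sup_I\|u\|+[u]_I\ls\|f\|+\|c\|_{L^2_zL^1_t}$.
\item If $f=0$ and $F=\cW_\mu^{1/2}F_0$, then $[u]_I\ls\|F_0\|_{L^2_tL^2_x}$.
\item If $f=0$ and $F=\chi_1^wF_0$, then $[u]_I\ls\|F_0\|_{Y'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{repro}, \eqref{schur} and Lemmas \ref{lem:xray} and \ref{lem:prop},
\begin{equation}\label{basic}
[u]_I\ls\|f\|+\|F^*\|_{L^2}+\delta^{1/2}\sup_I\|u\| .
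\end{equation}

(1) We have $F^*\ls\kk*\|c\|_{L^1_t}$. If $u_1$ solves the homogeneous equation, then
$$
\int_I|\la F,u_1\ra|\,dt\ls\|c\|_{L^2_zL^1_t}\|u_1^*\|_{L^2(G_8)}\ls\|c\|_{L^2_zL^1_t}\|u_1(0)\|.
$$
By duality this bounds $\sup_I\|u\|$, and \eqref{basic} applies.

(2) We have $\sup_I\|u\|\ls(\mu\tau)^{1/2}\|F_0\|_{L^2_tL^2_x}=\delta^{-1/2}\|F_0\|_{L^2_tL^2_x}$. Given $c\ge0$ in $L^2(G_{10})$, choose packets $\phi_{t,z}$ at $z_t$ that nearly attain $\cM(F(t))(z_t)$, and put $v=\int c(z)\phi_{t,z}\,dz$. Then $\int cF^*\,dz\ls\|F_0\|_{L^2_tL^2_x}[v]_I$. By \eqref{schur} and Lemma \ref{lem:xray}, $[v]_I\ls\|c\|_{L^2}$. This bounds $\|F^*\|_{L^2}$, and \eqref{basic} applies.

(3) Let $v$ solve the damped equation $(\p_t+iP_\mu+\beta_0\cW_\mu)v=\chi_1^wF_0$ with $v(0)=0$. The energy identity and Theorem \ref{thm:short} give
$$
\beta_0[v]_I^2\le\operatorname{Re}\int_I\la F_0,\chi_1^wv\ra\,dt\ls\|F_0\|_{Y'}^2 .
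$$
Since $u-v=\beta_0R_\mu\cW_\mu v$, the claim follows from (2).
\end{proof}

On an interval of length $K\tau$, part (1) gives $[e^{-itP_\mu}f]^2\ls K\|f\|^2$. We now improve the power of $K$. Du and Zhang \cite[Theorem 1.3 and \S2.1]{DZ} proved that, for $n\ge1$, $K\ge1$ and $\hat f$ supported in the unit ball of $\R^n$,
$$
\Bigl\|\sup_{0<s<K}|e^{is\Delta}f|\Bigr\|_{L^2(B_K)}\le C_\e K^{\frac n{2(n+1)}+\e}\|f\|_{L^2}.
$$
For such $f$ the kernel of $e^{is\Delta}$ decays rapidly beyond distance $CK$, so $B_K$ may be replaced by $\R^n$. We take $n=d-1$ and $\theta=1-\frac1{2d}$, and rescale each dyadic frequency block. Let $\HH\ge0$ be a $d\times d$ matrix of rank $d-1$ whose nonzero eigenvalues are comparable to $1$. Treating its null direction as a parameter, we get
\begin{equation}\label{max}
\int_{\R^d}\sup_{0\le s\le K}\bigl|e^{\frac i2s\HH:\p^2}b\bigr|^2\,dy\ls K^\theta\|b\|_{H^1}^2 .
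\end{equation}

\begin{theorem}\label{thm:gain}
There is $\gamma\in(0,\frac14]$ such that, with $K=\max(\tau,\delta)^{-\gamma}$ and $J=[0,K\tau]$,
$$
[e^{-itP_\mu}f]_J^2\ls K^\theta\|f\|^2 .
$$
\end{theorem}

\begin{proof}
The constant term in $\cW_\mu$ contributes $O(K\delta)\|f\|^2$. By the adjoint of Lemma \ref{lem:speed}(1), we may therefore replace $f$ by $\chi_5^wf$. By \eqref{repro} and Lemma \ref{lem:act}(3), we may then assume that $f=\int_{G_6}c(z)\phi_z\,dz$ with $\|c\|_{L^2}\le1$, where $\phi_z$ is supported in $B(x,1/\mu)$. In both steps the error is $O(\delta^N)$, which is harmless because $\mu|J|=K/\delta$.

Partition $x$-space into cubes $Q$ of side $K/\mu$, with centers $x_Q$, and put $n_{Q,\eta}^2=\int_Q|c(x,\eta)|^2\mu^d\,dx$. Collecting the amplitudes of the packets with $x\in Q$, we write
$$
f(x')=\int\sum_Q\mu^{d/2}e^{i\Psi_\mu(x',\eta)/h}\,b_{Q,\eta}\bigl(\mu(x'-x_Q)\bigr)\,\delta^{-d}d\eta .
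$$
Here $b_{Q,\eta}$ is supported where $|y|\ls K$, all its Sobolev norms are $O(n_{Q,\eta})$, and $\int\sum_Qn_{Q,\eta}^2\,\delta^{-d}d\eta\le1$.

Let $z_{Q,t}=(x_{Q,t},\eta)$ be the flow of $(x_Q,\eta)$, and let $\HH_Q=\HH(x_Q,\eta)$ be as in Lemma \ref{lem:act}(1). This matrix is of the kind allowed in \eqref{max}. Put $b_{Q,\eta}(s)=e^{\frac i2s\HH_Q:\p^2}b_{Q,\eta}$, and define
$$
v(t,x')=\int\sum_Q\mu^{d/2}e^{i(\Psi_\mu(x',\eta)-t|\eta|)/h}\,b_{Q,\eta}\bigl(t/\tau,\mu(x'-x_{Q,t})\bigr)\,\delta^{-d}d\eta .
$$

We first compare $v$ with the true solution. For $t\in J$ each summand is $K^Cn_{Q,\eta}$ times a packet at $z_{Q,t}$, of a fixed large order. We have $|\HH(z_{Q,t})-\HH_Q|\ls t^{1/2}$. So by Lemma \ref{lem:act}(1), $\p_t+iP_\mu$ maps the summand to a packet at $z_{Q,t}$ multiplied by
$$
K^Cn_{Q,\eta}\bigl(e(z_{Q,t})+\tau^{-1}t^{1/2}\bigr).
$$
By Lemma \ref{lem:xray}, the integral of this factor over $J$ is $O\bigl(K^C(\tau^{1/2}+\delta)n_{Q,\eta}\bigr)$. A packet at $z_{Q,t}$ is also a packet at the flow of any point within distance $1$ of $z_{Q,0}$, so the sum over $Q$ can be written as an integral. We may thus apply Lemma \ref{lem:unit}(1) on $O(K)$ consecutive intervals. If $\gamma$ is small, it gives
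$$
[e^{-itP_\mu}f-v]_J\ls K^C(\tau^{1/2}+\delta)\ls1 .
$$

It remains to bound $[v]_J$. For a fixed large $m$ let $|b|_y=\sum_{|\alpha|\le m}\sup_{B(y,1)}|\p^\alpha b|$. A partition of unity at spatial scale $1/\mu$ writes $v(t)$ as a superposition of packets of order $m$, with coefficients
$$
O\Bigl(\sum_Q|b_{Q,\eta}(t/\tau)|_{\mu(x-x_{Q,t})}\Bigr).
$$
For fixed $\eta$ the points $x_{Q,t}$ are separated by $\gtrsim K/\mu$. So \eqref{schur} and the Cauchy--Schwarz inequality bound $[v]_J^2$ by a constant times
$$
\int\sum_Q\int\la y/K\ra^{d+1}\sup_{0\le s\le K}|b_{Q,\eta}(s)|_y^2\,\Bigl(\int_J\Omega(x_{Q,t}+y/\mu,\eta)\,dt\Bigr)dy\,\delta^{-d}d\eta .
$$
The integral over $J$ is $O(\la y/K\ra^C)$. Indeed, if $|y|\le\mu$, then by \eqref{flow} the point $x_{Q,t}+y/\mu$ lies within $O\bigl((K\tau)^{1/2}|y|/\mu\bigr)=O\bigl(|y|/(K\mu)\bigr)$ of the flow of $(x_Q+y/\mu,\eta)$. So \eqref{temp} and Lemma \ref{lem:xray} apply. If $|y|>\mu$, then $\Omega\ls\mu\le|y/K|^2$.

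Finally,
$$
\int\la y/K\ra^C\sup_{0\le s\le K}|b_{Q,\eta}(s)|_y^2\,dy\ls K^\theta n_{Q,\eta}^2 .
$$
This follows from local Sobolev embedding and \eqref{max}. Derivatives commute with the flow, and
$$
y\,e^{\frac i2s\HH:\p^2}=e^{\frac i2s\HH:\p^2}(y-is\HH\p).
$$
Hence $(y/K)^\alpha\p^\beta b_{Q,\eta}(s)$ is a combination, with coefficients bounded for $s\le K$, of free solutions whose data are $O(n_{Q,\eta})$ in $H^1$. We conclude that $[v]_J^2\ls K^\theta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:model}]
Let $T=\frac12c_0\tau_0$. Let $S_\mu$ be $1$ plus the norm of $\chi_1^wR_\mu\chi_1^w:Y'\to Y$ on $[0,T]$, which is finite by Bernstein's inequality. Theorem \ref{thm:short} gives $S_{\mu_0}\ls1$.

Let $u=R_\mu\chi_1^wF$ with $\|F\|_{Y'}=1$. By the energy identity, $\sup_t\|u\|^2\le2S_\mu$. Divide $[0,T]$ into intervals $J$ of length at most $K\tau$, and each $J$ into $O(K)$ intervals $I$ of length at most $\frac12c_0\tau$. On $I\subset J$, the function $u$ is the sum of three parts, generated by the forcing before $J$, in $J$ but before $I$, and in $I$. We estimate them by Theorem \ref{thm:gain}, Lemma \ref{lem:unit}(1) and Lemma \ref{lem:unit}(3) respectively. With \eqref{add}, this gives
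\begin{align*}
\tau[u]^2_{[0,T]}&\ls\tau\sum_JK^\theta S_\mu+\tau\sum_JKS_\mu\|\mathbf 1_JF\|_{Y'}^2+\tau\sum_I\|\mathbf 1_IF\|_{Y'}^2\\
&\ls(K^{\theta-1}+K\tau)\,S_\mu .
\end{align*}
The same bound holds for the advanced solution $u'=R_\mu^*\chi_1^wF'$ with $\|F'\|_{Y'}=1$.

Now let $u=R_{2\mu}\chi_1^wF$. By Duhamel's formula and Lemma \ref{lem:diff},
$$
\int_0^T\la\chi_1^w(R_{2\mu}-R_\mu)\chi_1^wF,F'\ra\,dt=-i\tau\int_0^T\la\qq_\mu^wu,u'\ra\,dt .
$$
For the part $\chi_3\qq_\mu$ we use \eqref{dom} and the preceding bound at the scales $2\mu$ and $\mu$. For $(1-\chi_3)\qq_\mu\in\mu\,\mathcal S_{2\mu}$ we use Lemma \ref{lem:speed}(2) and $\tau\mu=\delta^{-1}$. The result is
$$
S_{2\mu}\le S_\mu+C\epsilon_\mu(S_\mu S_{2\mu})^{1/2},\qquad\epsilon_\mu=K^{\theta-1}+K\tau+\delta .
$$
Hence $S_{2\mu}^{1/2}\le(1+C\epsilon_\mu)S_\mu^{1/2}$. The number $\epsilon_\mu$ is bounded by a multiple of a fixed positive power of $\max(\tau,\delta)$. As $\mu$ runs through the scales, $\tau$ decreases geometrically from $\tau_0$, and $\delta$ increases geometrically to at most $1$. So $\sum_\mu\epsilon_\mu\ls1$, and $S_\mu\ls1$ at every scale.

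At the last scale $\mu\approx1/h$, the operator $P-P_\mu$ is bounded on $L^2$ because $a$ is Lipschitz. Let $S$ be the norm to be estimated. Duhamel's formula and the energy identity give $S\le S_\mu+C(S_\mu S)^{1/2}$, and therefore $S\ls1$.
\end{proof}

\section{Necessity of the hypotheses}\label{sec:ex}

In this section we prove Theorem \ref{thm:ex}. The first example is of the focusing type introduced in \cite{SS,ST1}. In the second, waves are held in a flat channel by reflection from negative curvature concentrated on its walls.

Let $g=|dx|^2+f(x)^2dy^2$ on $\R^{d-1}_x\times\R_y$. Each sectional curvature is $-\nabla^2f(X,X)/f$ for some $|X|\le1$. Suppose that on a neighborhood of $x=0$ we have $f^{-2}=1+V(x)\approx1$ and $|\nabla f|\ls1$. Suppose also that, for $n$ in an interval $\mathcal I\subset[\lambda,2\lambda]$, we have functions $v_n(x)$ supported in this neighborhood and numbers $0\le E_n\le\lambda^2$ with
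\begin{equation}\label{quasi}
\|(-\Delta_x+n^2V-E_n)v_n\|+\|\nabla v_n\|\ls\lambda\|v_n\| .
\end{equation}
Put $\omega_n=(n^2+E_n)^{1/2}$ and $u=\int_{\mathcal I}e^{i(ny-t\omega_n)}v_n(x)\,dn$. Then $\|(\p_t^2-\Delta_g)u\|\ls\lambda\|u(0)\|$. Since the $y$-frequency is comparable to $\lambda$, the data are $O(\lambda^{1/2}\|u(0)\|)$ in $H^{1/2}\times H^{-1/2}$, and the forcing term has the same size in $H^{-1/2}$.

Let $C_g$ be the best constant in Theorem \ref{thm:ex}. Duhamel's formula gives $\|u\|_{L^{q_d}([0,1]\times\R^d)}\ls C_g\lambda^{1/2}\|u(0)\|$. If for each $t\in[0,1]$ we have $|u|\gtrsim m^{-1/2}\|u(0)\|$ on a set of measure $m$, it follows that
\begin{equation}\label{lower}
C_g\gtrsim\bigl(m\lambda^{\frac{d+1}2}\bigr)^{-\frac1{d+1}} .
\end{equation}
In both examples $A$ is large, and $\lambda$ is then taken large depending on $A$.

(1) Let $f=f_0(|x|)$, where $f_0(\rho)=(1+A^4\rho^2)^{-1/2}$ for $\rho\le A^{-5}$. Continue $f_0$ so that it is concave on $[0,1]$ and constant on $[2,\infty)$, with $-C/A\le f_0'\le0$ and $f_0''\le C/A$. The sectional curvature is then at least $-C/A$, and $g$ tends to the Euclidean metric in $C^1$ as $A\to\infty$.

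Near $0$ we have $V=A^4|x|^2$. Let $v_n$ be $e^{-nA^2|x|^2/2}$, cut off to $|x|\le A^{-5}$, and let $E_n=(d-1)A^2n$ and $\mathcal I=[\lambda,2\lambda]$. Then \eqref{quasi} holds, and $\omega_n=n+\frac{d-1}2A^2+o(1)$. So we may take $m\approx(A\lambda^{1/2})^{1-d}\lambda^{-1}$, and \eqref{lower} gives $C_g\gtrsim A^{\frac{d-1}{d+1}}$.

(2) Put $\ell=A^{-1}\lambda^{-1/2}$. Let $U$ be the convex function $\sum_j(|x_j|-\ell)_+$, mollified at scale $\lambda^{-2}$ with a nonnegative kernel. Let $f=f_0(U)$, where $f_0$ is smooth, convex and increasing, and $f_0(\rho)=(1-\rho)^{-1/2}$ for $\rho\le\frac12$. Then $f\ge1$ is convex, so $g$ is complete with nonpositive curvature. Where all $|x_j|\le\frac1{2d}$ we have $V=-U$, and the mollification changes $n^2V$ by $O(1)$.

Let $\mathsf w$ solve $\mathsf w''+s\mathsf w=0$ with $\mathsf w(0)=0$ and $\mathsf w'(0)=1$. The Airy asymptotics give $|\mathsf w|\ls\la s\ra^{-1/4}$ and $|\mathsf w'|\ls\la s\ra^{1/4}$ for $s\ge0$. Let $v_n(x)=\prod_j\mathsf v(x_j)$, where $\mathsf v$ is the $C^1$ function
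$$
\mathsf v(s)=\begin{cases}\cos(\pi s/2\ell),&|s|\le\ell,\\[2pt]
-\frac{\pi}{2\ell}\,n^{-2/3}\,\mathsf w\bigl(n^{2/3}(|s|-\ell)\bigr),&|s|\ge\ell,\end{cases}
$$
cut off smoothly between $|s|=\frac1{4d}$ and $|s|=\frac1{2d}$. Before the cutoff, the outer part solves $\mathsf v''+n^2(|s|-\ell)\mathsf v=0$. Moreover
$$
\int_{|s|\ge\ell}\bigl(|\mathsf v|^2+\lambda^{-2}|\mathsf v'|^2\bigr)\ls\ell^{-2}\lambda^{-5/3}=A^3\lambda^{-1/6}\,\ell .
$$
So \eqref{quasi} holds with $E_n=(d-1)(\pi/2\ell)^2\approx A^2\lambda$.

Since $\p_n^2\omega_n\approx A^2\lambda^{-2}$, the function $\omega_n$ is within $\frac1{10}$ of an affine function on an interval $\mathcal I$ of length comparable to $\lambda/A$. We may therefore take $m\approx\ell^{d-1}A\lambda^{-1}$, and \eqref{lower} gives $C_g\gtrsim A^{\frac{d-2}{d+1}}$. This is unbounded when $d\ge3$. \qed

\end{document}
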